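# Finite-time blowup for the two-dimensional ideal magnetohydrodynamic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite-energy classical solution of the unforced incompressible ideal MHD equations on $\mathbb R^2$ whose vorticity and current both blow up in finite time. The initial velocity is smooth. The initial magnetic field is compactly supported and belongs to $H^{2+\alpha}$ for some $\alpha>0$, so the data lie in the standard local well-posedness class. Planar Euler flows are globally regular, so the singularity is caused by the Lorentz force.

## 1. Introduction

We consider
$$
\partial_tu+u\cdot\nabla u+\nabla p=B\cdot\nabla B,\qquad
\partial_tB+u\cdot\nabla B=B\cdot\nabla u,\qquad
\operatorname{div}u=\operatorname{div}B=0 \tag{1.1}
$$
on $\mathbb R^2$, and write $z=(u,B)$. We use the following standard facts (see [6]). For $\sigma>2$, divergence-free data in $H^\sigma$ generate a unique maximal solution $z\in C([0,T);H^\sigma)$. It conserves $\|z\|_2$, satisfies
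$$
\|z(t)\|_{H^\sigma}\le C\|z(0)\|_{H^\sigma}\exp\Big(C\int_0^t\|\nabla z\|_\infty\Big), \tag{1.2}
$$
and continues as long as the right side is finite.

### Previous results

Whether these planar solutions are always global is a long-standing open problem; see for example [7, 15]. Caflisch, Klapper and Steele [5] showed that blowup requires $\int_0^T(\|\operatorname{curl}u\|_\infty+\|\operatorname{curl}B\|_\infty)\,dt=\infty$. Small localized perturbations of a nonzero constant field are global [3], and certain current-sheet collapses are impossible [8].

The known singularities are of other kinds.

- In three dimensions, the Euler singularities of Elgindi [13], and the recent ones from smooth data [17, 1, 18], are MHD singularities with $B=0$.
- Dai and Yang [12] proved blowup of both fields in a one-dimensional model of MHD, by perturbing a singularity that is already present when $B=0$.
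- The instantaneous blowups of [10, 11] arise through non-uniqueness, immediately after a time at which the solution is still classical.

To my knowledge, no finite-energy solution of the planar system (1.1) was known to blow up from data in a local well-posedness class.

### The result

**Theorem.** *There are $\alpha>0$ and divergence-free fields $u_0\in H^\infty(\mathbb R^2)$ and $B_0\in H^{2+\alpha}(\mathbb R^2)$ with the following properties. Both $\operatorname{curl}u_0$ and $B_0$ are compactly supported, and $B_0$ is smooth away from the origin. The $H^{2+\alpha}$ solution of (1.1) with these data has a finite maximal time $T$. For some $c,C>0$ and all $t$ close to $T$,*
$$
\frac c{T-t}\le\|\operatorname{curl}u(t)\|_\infty\le\frac C{T-t},
\qquad
\|\operatorname{curl}B(t)\|_\infty\ge\exp\big(c\,(T-t)^{-c}\big).
$$

The solution is classical because $H^{2+\alpha}\subset C^{1,\alpha}$. The scaling $z\mapsto\lambda z(\lambda t,x)$ makes the data arbitrarily small. As in [13], the exponent $\alpha$ is small, and the case $B_0\in C^\infty$ is not settled here. The fields $u$ and $B$ themselves remain bounded.

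### The mechanism

Call a vector field *symmetric* if its $i$th component is odd in $x_i$ and even in the other variable. For a symmetric solution, define the *stretch* $s(t)$ by
$$
\nabla u(t,0)=\dot s(t)\operatorname{diag}(1,-1),\qquad s(0)=0 .
$$
Suppose that $s$ descends to $-L$ and returns. Place a weak magnetic seed very near the origin. During the excursion, the curl of its Lorentz force is amplified by $e^{2L}$. This deposits vorticity, which remains after the field has become weak again.

We design the seed so that this vorticity drives a new excursion of the stretch, to about $+1.1L$, in a shorter time. The new excursion activates a smaller seed, and so on. Each seed has $\dot H^2$ norm $e^{-cL}$ and length scale $e^{-O(L)}$, which gives the positive exponent $\alpha$.

Cascades in which outer layers strain inner ones are due to Córdoba, Martínez-Zoroa and Zheng [9]. As in [17, 18], we correct each stage to an exact solution. Producing a large strain from vorticity spread over many scales is an idea from [4, 13, 16]. Section 5 uses the Lagrangian displacement of Frieman and Rotenberg [14].

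We write $\nabla^\perp=(-\partial_{x_2},\partial_{x_1})$. Stream functions and vorticities are odd in each variable, and are specified on the first quadrant.

## 2. The Biot–Savart law in logarithmic coordinates

Parametrize the open first quadrant by $\zeta=(r,h)\in\mathbb R^2$, where
$$
x_1=e^{-r-h},\qquad x_2=e^{-r+h},\qquad dx=2e^{-2r}\,dr\,dh .
$$
A bare $\partial$ denotes differentiation in $\zeta$, and $\nabla$ denotes differentiation in $x$. Put $|f|_k=\|f\|_{C^{k,1/2}(\mathbb R^2_\zeta)}$. The $C^k$ norms in Sections 2 and 4 are also taken in $\zeta$.

Let $\omega$ be smooth, odd in each $x_i$, and supported in $\{|\zeta|\le R_0\}$ on the quadrant, with $R_0\ge2$. Set
$$
v=\nabla^\perp\Delta^{-1}\omega,\qquad
V=(v\cdot\nabla r,\ v\cdot\nabla h)=\frac12\Big(-\frac{v_1}{x_1}-\frac{v_2}{x_2},\ \frac{v_2}{x_2}-\frac{v_1}{x_1}\Big),
$$
$$
\Sigma(r)=\frac2\pi\int_{-\infty}^r\int_{\mathbb R}\frac{\omega(r',h)}{\cosh^22h}\,dh\,dr' .
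$$
The Biot–Savart formula gives $\partial_{x_1}v_1(0)=\frac1\pi\int_{\mathbb R^2}x_1x_2|x|^{-4}\omega\,dx=\Sigma(\infty)$.

**Lemma 2.1.** *The following hold with constants independent of $R_0$.*

1. $|\partial V|_{k-1}\le C_k|\omega|_k$ *for* $k\ge1$.
2. $|V(r,h)+(0,\Sigma(r))|\le C(1+|h|)\,|\omega|_1$.
3. $\|V\|_\infty+\|\nabla v\|_\infty+\|\partial\nabla v\|_\infty\le CR_0|\omega|_1$.
4. *If $\omega$ is supported in $\{|h|\ge h_0\}$, then* $\|V\|_{C^k}\le C_kR_0e^{-h_0/3}|\omega|_k$.

Part 2 is a version of the key lemma of Kiselev and Šverák [16].

*Proof.* Put $\sigma=\partial_{x_1}v_1=-\partial_{x_1}\partial_{x_2}\Delta^{-1}\omega$. Then
$$
\frac{v_1}{x_1}=\int_0^1\sigma(\lambda x_1,x_2)\,d\lambda,\qquad
\frac{v_2}{x_2}=-\int_0^1\sigma(x_1,\lambda x_2)\,d\lambda .
$$
These are averages of translates of $\sigma$ in the $\zeta$-plane. It therefore suffices to prove parts 1 and 4 with $\sigma$ in place of $V$.

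The operators $\partial_r,\partial_h$ are linear combinations of the $x_i\partial_{x_i}$. The commutator of $x_i\partial_{x_i}$ with the Fourier multiplier $a(\xi)$ is the multiplier $-\xi_i\partial_{\xi_i}a$. Hence $\partial^k\sigma$ is a finite sum of terms $\mathcal Tf$. Here $f$ is a $\zeta$-derivative of $\omega$ of order at most $k$, and the symbol of $\mathcal T$ is smooth away from zero, homogeneous of degree zero, and odd in each variable.

Fix $x$ in the quadrant. By scaling and symmetry, assume $|x|=1$ and $x_1\ge x_2$. With a smooth cutoff, write $f=f_1+f_2$, where $f_1$ is supported within distance $1/2$ of $x$ and $f_2$ vanishes within distance $1/4$. The kernel bounds give $|\nabla\mathcal Tf_2|\le C\|f\|_\infty$ within distance $1/5$ of $x$.

The support of $f_1$ stays away from the vertical axis, so
$$
\|f_1(\cdot+(\lambda,0))-f_1\|_\infty\le C|\lambda|^{1/2}|f|_0 .
$$
The kernel of each Littlewood–Paley piece $\dot\Delta_j\mathcal T$ is odd in its first variable. Therefore $\|\dot\Delta_j\mathcal Tf_1\|_\infty\le C2^{-j/2}|f|_0$, and so $[\mathcal Tf_1]_{C^{1/2}_x}\le C|f|_0$. It follows that
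$$
|\partial^k\sigma(\zeta)-\partial^k\sigma(\zeta')|\le C_k|\omega|_k|\zeta-\zeta'|^{1/2}\qquad(|\zeta-\zeta'|\le1,\ k\ge0).
$$
For $k\ge1$, the mean value theorem and the bounds of orders $k-1$ and $k$ also control $\|\partial^k\sigma\|_\infty$. This proves part 1.

In part 4, the support of $f_1$ has area at most $Ce^{-2h_0}$. Thus
$$
\|\mathcal Tf_1\|_\infty\le C\|\mathcal Tf_1\|_2^{1/3}[\mathcal Tf_1]_{C_x^{1/2}}^{2/3}\le Ce^{-h_0/3}|f|_0 .
$$
Also $|\mathcal Tf_2(x)|\le C\int|f(y)||y|^{-2}dy\le CR_0e^{-2h_0}\|f\|_\infty$. This proves part 4.

By part 1 and scaling, it suffices to prove part 2 at $x=(1,1)$. The vorticity in $|y|\le4$ contributes $O(\|\omega\|_\infty)$ to $v(x)$. By Taylor expansion at the origin, the rest contributes $\Sigma_{\rm out}(1,-1)+O(\|\omega\|_\infty)$, where $\Sigma_{\rm out}$ is the integral defining $\Sigma$ taken over $|y|>4$. That region differs from $\{r<0\}$ only inside $\{|r|\le|h|+2\}$. Hence $\Sigma_{\rm out}=\Sigma(0)+O(\|\omega\|_\infty)$.

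Finally, $\nabla v$ and $\partial\nabla v$ are sums of homogeneous multipliers of degree zero applied to $\omega$ and $\partial\omega$. These functions are supported in $|x|\le e^{CR_0}$ and have $C_x^{1/2}$ norms at most $e^{CR_0}|\omega|_1$. The usual logarithmic estimate for singular integrals gives part 3. ∎

## 3. A control problem

Vorticity spread over many scales will modify the stretch according to
$$
y(\theta,\rho)=\gamma(\theta)+\int_0^\theta\!\!\int_0^\rho w\big(\rho',y(\theta',\rho')\big)\,d\rho'\,d\theta',\qquad(\theta,\rho)\in[0,1]^2. \tag{3.1}
$$
Here $\theta$ is rescaled time, $\rho$ is logarithmic depth, $\gamma$ is the incoming stretch, and $w$ is the vorticity profile. For continuous $\gamma$ and $w\in C_c^\infty$, there is a unique solution. By Gronwall's inequality, $y-\gamma$ and $\partial_\theta(y-\gamma)$ depend continuously on $\gamma$, all in the uniform norm.

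Define the compact subset of $C([0,1])$
$$
\Gamma_K=\{\gamma\text{ Lipschitz}:\ \gamma(0)=0.1,\ \gamma(1)=0.2,\ K^{-1}\le\gamma'\le K\text{ a.e.}\}.
$$
A *control* is a tuple $(w,\theta_1,\theta_2,\rho_1,\nu)$ with
$$
w\in C_c^\infty\big((0,1)\times(0.12,0.48)\big),\quad 0<\theta_1<\theta_2<\min(1,\theta_1+\tfrac12),\quad0<\rho_1<1,\quad\nu\ge K.
$$

**Lemma 3.1.** *There are $K\ge40$ and a finite list of controls such that, for each $\gamma\in\Gamma_K$, some listed control gives the following inequalities, with a margin independent of $\gamma$.*

- **(M1)** $-0.91<y<1.11$ *on* $[0,\theta_2]\times[0,1]$.
- **(M2)** $\min_{[0,\theta_1]}y(\cdot,1)>-0.1$, $\ \max_{[0,\theta_1]}y(\cdot,1)>1.09$, *and* $y(\theta_2,1)<-0.23$.
- **(M3)** $2\nu<-\partial_\theta\big(y(\cdot,1)-\gamma\big)<K\nu/10$ *on* $[\theta_1,\theta_2]$.
- **(M4)** $y(\cdot,\rho_1)<-0.6$ *on* $[\theta_1,\theta_2]$.

*The same inequalities can be achieved for $\gamma=0$ if $w$ may be supported in $(0,1)\times(-1,1)$.*

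*Proof.* A *move* with profile $\chi\in C_c^\infty(\mathbb R)$ and strength $\lambda\geq0$ replaces a path $g$ by $Y(\cdot,\lambda)$, where
$$
\partial_\lambda Y(\theta,\lambda)=\int_0^\theta\chi(Y(\theta',\lambda))\,d\theta',\qquad Y(\cdot,0)=g .
$$
The result on $[0,\theta]$ depends only on $g|_{[0,\theta]}$. Any finite sequence of moves is realized in (3.1) by $w=\sum_i\beta_i(\rho)\chi_i(y)$, with nonnegative bumps $\beta_i$ having successive disjoint supports. We use two kinds of moves.

*Lifts.* Suppose $K^{-1}\le g'\le K$, and let $J\subset(g(0),g(1))$ be a compact interval. Take $0\le\chi\le1$ supported in $J$ and equal to one on an interval of length $l>0$. Then $Y\ge g$ and $g'\le\partial_\theta Y\le K+\lambda$. Where $g\le\min J$ we have $Y=g$. Where $g\ge\max J$ we have $Y=g+d(\lambda)$, with
$$
d'(\lambda)=\int_0^1\chi(Y)\,d\theta\ge\frac l{K+\lambda}.
$$
So the height $d$ of a lift can be any positive number.

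*The drop.* Fix $0\le\chi_0\in C_c^\infty((0.4,0.48))$ with $\chi_0(0.45)>0$. Apply the profile $-\chi_0$ to the constant path $0.45$. By scaling and uniqueness, the result has the form $f(\lambda\theta)$, where
$$
f(0)=0.45,\qquad\sigma f'(\sigma)=-\int_0^\sigma\chi_0(f).
$$
Thus $f'<0$ on $[0,\infty)$ and $f\to-\infty$. Define $\lambda_0$ and $\sigma_1\in(0,1)$ by $f(\lambda_0)=-0.9$ and $f(\lambda_0\sigma_1)=-0.7$. Set
$$
K=40\,\frac{\max_{[0,\lambda_0]}|f'|}{\min_{[0,\lambda_0]}|f'|}.
$$

Now fix $\gamma\in\Gamma_K$ and define $\theta_0$ by $\gamma(\theta_0)=0.15$. For small $\varepsilon>0$, write $\theta=\theta_0+\varepsilon\sigma$ with $0\le\sigma\le1$. Perform three moves.

**I.** Lift by $0.3$, using $J=[0.15,0.15+\varepsilon^2]$. The path is unchanged on $[0,\theta_0]$. It lies in $[0.15,0.45+K\varepsilon]$ for $0\le\sigma\le1$, and equals $0.45+O(\varepsilon)$ for $\sigma\ge K\varepsilon$.

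**II.** Apply $-\chi_0$ with strength $\lambda_0/\varepsilon$. Nothing changes on $[0,\theta_0]$. The path before this move differs from $0.45$ by $O(\varepsilon)$ in $L^1(d\sigma)$. By Gronwall's inequality, the increment at strength $\lambda/\varepsilon$ is
$$
f(\lambda\sigma)-0.45+O(\varepsilon).
$$
For $\sigma\ge K\varepsilon$, its $\sigma$-derivative is $\lambda f'(\lambda\sigma)+O(\varepsilon)$.

**III.** Apply the profile and strength that would lift the original path $\gamma$ by $0.65$, using $J=[0.13,0.14]$. These do not depend on $\varepsilon$. On $[0,\theta_0]$ the move acts as it does on $\gamma$, so the values stay in $[0.1,0.8]$. On $[\theta_0,\theta_0+\varepsilon]$ the increment is $d+O(\varepsilon)$, where $d$ increases from $0$ to $0.65$ during the move. Its $\theta$-derivative is $O(1)$.

For $K\varepsilon\le\sigma\le1$, the final path is $f(\lambda_0\sigma)+0.65+O(\varepsilon)$. Up to $O(\varepsilon)$, it descends from $1.1$, through $-0.05$ at $\sigma_1$, to $-0.25$. Take
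$$
\theta_1=\theta_0+\varepsilon\sigma_1,\qquad\theta_2=\theta_0+\varepsilon,\qquad\nu=\frac{\lambda_0}{3\varepsilon}\min_{[0,\lambda_0]}|f'|,
$$
and take $\rho_1$ between moves II and III. Then (M1)–(M4) hold for small $\varepsilon$. They persist, with a uniform margin, on a neighborhood of $\gamma$. Compactness gives the finite list.

For $\gamma=0$, first apply a move of strength $0.2$ whose profile equals one on $[0,0.2]$. This produces the path $0.2\theta$, to which I–III apply. ∎

Fix $K$ and these controls, including the one for $\gamma=0$. Let $\vartheta$ be the smallest of their values of $1/(K\nu)$.

## 4. One magnetic layer

**Definition.** A smooth function $s$ on $[0,T]$, with $s(0)=0$ and $T\le1$, is *admissible with parameters* $(L;t_-,t_*,T)$ if $0\le t_-<t_*<T$ and, with $\tau=T-t_*$, the following hold.

- **(A1)** $|s|\le0.92L$ on $[0,t_-]$.
- **(A2)** On $[t_-,t_*]$ we have $\min s=-L$ and $s\le0.1L$.
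- **(A3)** The path $\gamma(\theta)=s(t_*+\tau\theta)/L$ belongs to $\Gamma_K$.
- **(A4)** $\tau\ge\vartheta(T-t_-)$, $\ \tau\ge e^{-\sqrt L}$, and $|\dot s|\le e^{\sqrt L}$.

For an admissible $s$, choose a control for $\gamma$ by Lemma 3.1, and put
$$
\underline t=t_*+\theta_1\tau,\qquad\bar t=t_*+\theta_2\tau,\qquad U=\dot s(t)(x_1,-x_2).
$$

**Proposition 4.1.** *There are absolute constants $c,C>0$ with the following property. Given $N\ge1$, let $s$ be admissible with $L$ sufficiently large in terms of $N$. Then there are smooth symmetric divergence-free fields $Z=(v,b)$ on $[0,\bar t]$ satisfying (a)–(g).*

**(a)** $v(0)=0$ *and* $\|\nabla b(0)\|_\infty+\|\nabla^2b(0)\|_2\le e^{-0.03L}$.

**(b)** *For some $F$ with $\|F(t)\|_2\le e^{-NL}$,*
$$
\begin{aligned}
\partial_tv+(U+v)\cdot\nabla v+v\cdot\nabla U+\nabla p&=b\cdot\nabla b+F,\\
\partial_tb+(U+v)\cdot\nabla b&=b\cdot\nabla(U+v).
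\end{aligned}
$$

**(c)** *Both $b$ and $\operatorname{curl}v$ are supported in $e^{-CL}\le|x|\le e^{CL}$, and $|\nabla^iZ|\le e^{CL}(1+|x|)^{-3-i}$ for $0\le i\le1000$.*

**(d)** *With $g=\|\nabla(b\cdot\nabla b)\|_\infty+\|b\cdot\nabla\nabla v\|_\infty$,*
$$
\int_0^{\bar t}\|\nabla v\|_\infty\,dt\le CL,\qquad\int_0^{\bar t}(\bar t-t)\,g\,dt\le C.
$$

**(e)** *On $[0,t_-]$ we have $\|\nabla v\|_\infty\le e^{-0.1L}$ and $\|\nabla b\|_\infty\le e^{-L/2+2|s(t)|}$.*

**(f)** *We always have $\|\operatorname{curl}v\|_\infty\le C/\tau$. On $[\underline t,\bar t]$ we have $\|\operatorname{curl}v\|_\infty\ge c/\tau$ and $\|\operatorname{curl}b\|_\infty\ge e^{0.4L}$.*

**(g)** *Let $s^+$ be any smooth function on $[0,\bar t]$ with $s^+(0)=0$ and $|\dot s^+-\dot s-\partial_{x_1}v_1(t,0)|\le1$. Then a restriction of $-s^+$ is admissible with parameters $(L^+;t_*,t^+,T^+)$, where*
$$
1.09L\le L^+\le1.11L,\qquad\underline t<t^+<T^+<\bar t,\qquad T^+-t^+\ge\vartheta\tau .
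$$

*There is also an initial layer. For $s=0$, $t_*=0$, $T=1$ and any large $L$, there is $Z=(v,0)$ satisfying (b) with $F=0$, as well as (c), (d), (g) and the upper bound in (f).*

*Proof.* We choose a small absolute constant $\delta$, then an integer $k\ge1002$ depending on $N$, and then take $L$ large. Until Step 5, the constants $C$ and those in $O(\cdot)$ are independent of $\delta,k,L$, and $C_i$ may depend on the order $i$. The notation $o(\cdot)$ refers to $L\to\infty$ with $\delta,k$ fixed, uniformly over admissible paths.

### Step 1. The seed

For $b=\nabla^\perp\psi$, the curl of $b\cdot\nabla b$ is
$$
\mathcal N\psi=\mathcal N_1\psi+\mathcal N_2\psi,\qquad
\mathcal N_i\psi=\nabla^\perp\psi\cdot\nabla\partial_{x_i}^2\psi
=\tfrac12e^{2r}(\psi_h\partial_r-\psi_r\partial_h)\,\partial_{x_i}^2\psi. \tag{4.1}
$$
Use $x_1\partial_{x_1}=-\frac12(\partial_r+\partial_h)$. For a function $P(r)$, and $Q=\frac14(3P-4P'+P'')$, we find
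$$
\partial_{x_1}^2(e^{-2r-h}P)=e^hQ,\qquad
\mathcal N_1(e^{-2r-h}P)=n:=PQ-\tfrac12(PQ)'. \tag{4.2}
$$
If $P$ is periodic, the mean of $n$ is $\frac14\langle3P^2-P'^2\rangle$. This is positive for a wide bump and negative for a narrow one. We can therefore fix smooth functions $P_\pm$, with a common period and disjoint supports, such that the corresponding $n_\pm$ have means $\pm1$.

Choose $\chi\in C_c^\infty((0,1)\times(0.12,0.48))$ equal to one on $\operatorname{supp}w$ and near $(\rho_1,0.3)$. Put $f_\pm=(\chi\pm w)/2$, so that $f_+^2-f_-^2=w$. Define
$$
W=\frac{\pi\delta}{2\tau},\qquad I=\int_0^Te^{-2s}dt,\qquad q(t)=\frac1I\int_0^te^{-2s}dt',\qquad\epsilon^2=\frac WI,
$$
$$
\psi_0=m\sum_\pm f_\pm\Big(\frac{\delta r}L,\frac hL\Big)P_\pm(r),\qquad m(r,h)=\epsilon\,e^{-2r-h}.
$$
By (4.2) and disjointness of the supports,
$$
\mathcal N_1\psi_0=\epsilon^2\Omega_0,\qquad
\Omega_0=\sum_\pm f_\pm^2\Big(\frac{\delta r}L,\frac hL\Big)n_\pm(r)+O(L^{-1}),\qquad|\Omega_0|_i\le C_i. \tag{4.3}
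$$
Admissibility gives $\delta\le W\le e^{o(L)}$ and $e^{2L-2-\sqrt L}\le I\le e^{2L}$. Consequently
$$
\epsilon=e^{-L+o(L)},\qquad W\dot q\le e^{-0.15L}\ \text{ outside }[t_-,t_*],\qquad\int_0^TWq\,dt\le C\delta. \tag{4.4}
$$
The last bound uses $T-t_-\le\tau/\vartheta$.

### Step 2. A regularized evolution

Let $\phi$ be smooth and supported in the unit disc, with integral one and vanishing moments of orders $1,\dots,k$. Put $\mu=e^{L/1000}$, and let $S$ be convolution in $\zeta$ with $\mu^2\phi(\mu\zeta)$. With $v=\nabla^\perp\Delta^{-1}\omega$, solve
$$
(\partial_t+(U+v)\cdot\nabla)\omega=\mathcal N(S\psi),\qquad
(\partial_t+(U+v)\cdot\nabla)\psi=0,\qquad(\omega,\psi)(0)=(0,\psi_0). \tag{4.5}
$$
Set $b=\nabla^\perp\psi$. This is the planar Euler vorticity equation with a source that is a smoothing function of a transported scalar. The usual iteration gives a smooth local solution. It continues as long as $|\omega|_1$ is bounded and the supports remain in a compact subset of the $\zeta$-plane.

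In that plane the transport field is $V-(0,\dot s)$. Write its flow as $\Xi_t(a)=(R,H)$, with label $a=(r,h)$. Put $\Theta_t=\Xi_t^{-1}$ and $\Theta^0_t(r,h)=(r,h+s(t))$. Then $\psi=\psi_0\circ\Theta$, and $\Theta-\Theta^0$ solves the transport equation with source $-V$.

We make the bootstrap assumption
$$
\big|\mathcal N(S\psi)-W\dot q\;\Omega_0\circ\Theta^0\big|_k\le e^{-L/2000}. \tag{4.6}
$$
It holds strictly at $t=0$, by (4.4) and (4.12) below.

Lemma 2.1(1) and the standard tame transport estimate in Hölder spaces [2, Chapter 3] give
$$
|\omega(t)|_i\le C_i\int_0^t\big(|\mathcal N(S\psi)|_i+|\omega|_1|\omega|_i\big)\,dt'\qquad(i\ge1). \tag{4.7}
$$
For $i=1$, use (4.4) and a continuity argument with $\delta$ small. For higher $i$, use Gronwall's inequality. Apply the same transport estimate to $\partial(\Theta-\Theta^0)$. For $1\le i\le k$ this gives
$$
|\omega|_i\le C_i\big(Wq+e^{-L/2000}\big),\qquad\int_0^t|\omega|_i\le C_i\delta,\qquad|\partial\Theta-\mathrm{Id}|_{i-1}\le C_i\delta. \tag{4.8}
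$$
In particular $\partial\Xi=\mathrm{Id}+O(\delta)$. Incompressibility gives $\det\partial\Xi=e^{2(R-r)}$, so $R=r+O(\delta)$.

The functions $\omega\circ\Xi$ and $(S\psi)\circ\Xi$ are supported within distance one of $\operatorname{supp}\psi_0$, and hence in
$$
\mathcal A=[0,L/\delta]\times[0.12L,0.48L].
$$
Thus $|\Sigma|\le C\delta^{-1}L|\omega|_1$ and $|\partial_r\Sigma|\le C|\omega|_1$. For labels with $|h|\le L$, Lemma 2.1(2) and Gronwall's inequality give first $|H|\le CL$ and then
$$
H(t,r,h)=h-s(t)-\int_0^t\Sigma(t',r)\,dt'+O(\delta L). \tag{4.9}
$$
So Lemma 2.1 applies with $R_0=CL/\delta$.

We next bound the magnetic terms. For $a\in\mathcal A$ and $i\le k$, the $C^i$ norm of $\psi$ on the disc of radius two about $\Xi_t(a)$ is at most $C_im(a)$. On the concentric unit disc, the $C^{k+4}$ norm of $S\psi$ is at most $C_k\mu^4m(a)$. At the center,
$$
x_1^{-2}=e^{2R+2H},\qquad x_2^{-2}=e^{2R-2H},\qquad e^{2R}m(a)\asymp\epsilon e^{-h}.
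$$
In particular, $b_i/x_i$ and its first two $\zeta$-derivatives are $O(\epsilon e^{-h})$. Put
$$
E(t)=\epsilon^2\sup_{a\in\mathcal A}e^{2|H|-2h}.
$$
Since $x_i/x_j\le e^{2|H|}$, these bounds and (4.1) give
$$
|\mathcal N(S\psi)|_k\le C_k\mu^8E,\qquad\|\nabla(b\cdot\nabla b)\|_\infty\le CE, \tag{4.10}
$$
$$
|\nabla b|\circ\Xi\le C\epsilon e^{2|H|-h},\qquad|b_i/x_i|\le C\epsilon. \tag{4.11}
$$
Finally, $2|H|-2h=\max\{-2(h-H),\,2(h-H)-4h\}$. Therefore
$$
-0.925L\le h-H\le1.12L\ \text{ on }\mathcal A
\quad\Longrightarrow\quad E+|\mathcal N(S\psi)|_k\le e^{-0.14L}. \tag{4.12}
$$

### Step 3. The field deposits vorticity

First let $t\le t_-$. By (4.4), (4.8) and Lemma 2.1(3), $\|V\|_\infty=o(1)$. Hence $H=h-s+o(1)$, and (A1) makes (4.12) applicable. This strictly improves (4.6). Inserting the improved source bound in (4.7) gives
$$
|\omega|_k+\|V\|_{C^k}+\|\nabla v\|_\infty\le e^{-0.1L}\qquad(t\le t_-). \tag{4.13}
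$$

Next let $t_-\le t\le t_*$. As long as $H\ge0.019L$ on $\mathcal A$, Lemma 2.1(4) gives $\|V\|_{C^k}\le e^{-0.006L}$. Then (A2) gives $H=h-s+o(1)\ge0.02L-o(1)$. So the condition on $H$ persists, and
$$
\|\Theta-\Theta^0\|_{C^k}\le C_ke^{-0.006L},\qquad E\le CW\dot q\le e^{o(L)}. \tag{4.14}
$$
Put $\psi^0=\psi_0\circ\Theta^0$. The local $C^{k+4}$ norm of $S\psi-\psi^0=S(\psi-\psi^0)+(S-1)\psi^0$ is at most
$$
C_km\,(\mu^4e^{-0.006L}+\mu^{-1})\le C_km/\mu .
$$
Because $\Theta^0$ is a diagonal area-preserving linear map in $x$,
$$
\mathcal N_1\psi^0=e^{-2s}(\mathcal N_1\psi_0)\circ\Theta^0=W\dot q\;\Omega_0\circ\Theta^0 .
$$
The term $\mathcal N_2(S\psi)$ obeys the first bound in (4.10) with an extra factor $e^{-4H}\le e^{-0.076L}$. Thus the left side of (4.6) is at most $e^{o(L)}/\mu$, which again is a strict improvement.

We record two consequences. First, $\Sigma$ is exponentially small on $[0,t_*]$, by (4.13) and the lower bound on $H$. Second, integrating (4.6) along the flow and using (4.4) and (4.14) gives
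$$
\omega\circ\Xi=W\big(\Omega_0+o(1)\big)\qquad(t\ge t_*). \tag{4.15}
$$

### Step 4. The vorticity drives a new excursion

For $t=t_*+\tau\theta$, define
$$
\tilde y(\theta,\rho)=\gamma(\theta)+\frac1L\int_{t_*}^t\Sigma(t',\rho L/\delta)\,dt' .
$$
Then $|\tilde y|\le C$, and (4.9) becomes
$$
h-H=L\,\tilde y(\theta,\delta r/L)+O(\delta L)\qquad(0\le r\le L/\delta,\ |h|\le L). \tag{4.16}
$$
Since $\partial_hH=1+O(\delta)$ everywhere, the equation $H(t,r,h)=0$ has a unique solution $h^*(t,r)$. It satisfies $|\partial_rh^*|\le C\delta$. By (4.16) at $h=0$, it also satisfies $h^*/L=\tilde y+O(\delta)$.

Changing to labels in the definition of $\Sigma$ gives
$$
\Sigma(t,r_0)=\frac2\pi\iint_{R<r_0}\frac{\omega\circ\Xi}{\cosh^22H}\,\det\partial\Xi\;dh\,dr .
$$
Replacing $\{R<r_0\}$ by $\{r<r_0\}$ costs $O(W)$. Use (4.3), (4.15) and $\int_{\mathbb R}\cosh^{-2}(2H)\,dH=1$. For $0\le r\le L/\delta$, the integral in $h$ equals
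$$
W\Big[\sum_\pm f_\pm^2\Big(\frac{\delta r}L,\frac{h^*}L\Big)n_\pm(r)+O(\delta)\Big].
$$
The coefficients of $n_\pm$ have total variation $O(1)$ on $[0,L/\delta]$. Integrating by parts in $r$, we can replace $n_\pm$ by their means $\pm1$ at a further cost $O(W)$. Since $2W/\pi=\delta/\tau$, we conclude that
$$
\partial_\theta(\tilde y-\gamma)=\frac\tau L\,\Sigma(t,\rho L/\delta)=\int_0^\rho w\big(\rho',\tilde y(\theta,\rho')\big)\,d\rho'+O(\delta).
$$
Let $y$ be the solution of (3.1). Gronwall's inequality gives
$$
|\tilde y-y|+|\partial_\theta(\tilde y-y)|\le C\delta. \tag{4.17}
$$
For small $\delta$, (M1) and (4.16) now imply the hypothesis of (4.12). This strictly improves (4.6) for $t\ge t_*$ as well. Hence the solution exists on $[0,\bar t]$ and all the estimates above hold there.

### Step 5. Verification of (a)–(g)

We begin with (f) and (g), which impose the last smallness conditions on $\delta$.

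**(f)** The vorticity bounds follow from (4.8) and (4.15). For the lower bound, note that $f_++f_-=1$ near $(\rho_1,0.3)$, and that $n_\pm$ are nonzero with disjoint supports.

The same reasoning applies to $Q_\pm$. So there is a label with $h=0.3L$ and $r=\rho_1L/\delta+O(1)$ at which $|\sum_\pm f_\pm Q_\pm|\ge c$. At its image, (4.2) and (4.8) give
$$
\Delta\psi=m\,e^{2R+2H}\Big(\sum_\pm f_\pm Q_\pm+O(\delta)+O(e^{-4H})\Big).
$$
On $[\underline t,\bar t]$, (M4), (4.16) and (4.17) give $H\ge0.89L$. Thus $|\Delta\psi|\ge c\,\epsilon e^{2H-h}\ge e^{0.4L}$.

**(g)** We have $|s^+-s|\le2$ on $[0,t_*]$. On $[t_*,\bar t]$, the function $s^+(t_*+\tau\theta)/L$ is within $C\delta$ of $y(\cdot,1)$ in $C^1$, by (4.17). Take $\delta$ small compared with the margin in Lemma 3.1.

Then $L^+=\max s^+$ lies in $[1.09L,1.11L]$. Since $0<\gamma'\le K\le\nu$, (M3) gives
$$
\nu\le-\frac\tau L\,\dot s^+\le\frac{K\nu}{10}\qquad\text{on }[\underline t,\bar t]. \tag{4.18}
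$$
By (M2), $s^+$ takes the values $-0.1L^+$ and $-0.2L^+$ at unique times $t^+<T^+$ in this interval.

Condition (A1) for $-s^+$ follows from $L+2\le0.92\cdot1.09L$. Condition (A2) follows from (M2) and (4.18). The new rescaled path has mean slope $0.1$, and any two of its slopes have ratio at most $K/10$. This gives (A3).

Finally, (4.18) gives $T^+-t^+\ge\tau/(K\nu)\ge\vartheta\tau$. Also $T^+-t_*\le\tau$ and $|\dot s^+|\le CLe^{\sqrt L}$. These imply (A4) for large $L$.

From now on $\delta$ is fixed, and constants may depend on it.

**(a)** We have $\|\nabla b(0)\|_\infty\le C\epsilon e^{0.48L}$ and
$$
\|\nabla^2b(0)\|_2^2\le C\int_{\mathcal A}m^2x_1^{-6}e^{-2r}\,d\zeta=C\epsilon^2\int_{\mathcal A}e^{4h}\,d\zeta\le e^{-0.08L+o(L)}.
$$

**(b)** By (4.5), the equations hold with $F=b^S\cdot\nabla b^S-b\cdot\nabla b$, where $b^S=\nabla^\perp S\psi$. The moment conditions give $\|F\|_2\le C_ke^{CL}\mu^{2-k}$. Choose $k$ large in terms of $N$.

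**(c)** This follows from (4.8) and the support bound $|\zeta|\le CL$. The decay of $v$ uses $\int\omega=\int x_i\omega=0$. Factors depending on $k$ are at most $e^L$ for large $L$, so $C$ is independent of $N$.

**(d)** The first estimate follows from Lemma 2.1(3) and (4.8). That lemma and (4.11) also give $\|b\cdot\nabla\nabla v\|_\infty\le C\epsilon L|\omega|_1\le1$. By (4.10), (4.12) and (4.14), $g\le C(1+W\dot q)$. Integrate by parts and use (4.4).

**(e)** Use (4.13), and (4.11) with $H=h-s+o(1)$.

For the initial layer, take $\psi=0$ and $\omega(0)=Ww(\delta r/L,h/L)$, with the control for $\gamma=0$. Then (4.5) is the Euler equation. Estimates (4.8) and (4.9) hold with $q=1$ and $\mathcal A=[0,L/\delta]\times[-L,L]$. Since $\omega\circ\Xi=\omega(0)$, Step 4 applies with no averaging in $r$. The remaining arguments are unchanged. ∎

## 5. Stability in the presence of large currents

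The layers have exponentially large magnetic gradients, so (1.2) is too crude for gluing them together. The next lemma replaces $\nabla B$ in the growth rate by quantities controlled by Proposition 4.1(d).

Let $z=(u,B)$ be an $H^\infty$ solution of (1.1) on $[0,T]$, with $T\le1$ and $\|\nabla B(0)\|_\infty\le1$. Write
$$
D=\partial_t+u\cdot\nabla,\qquad\partial_B=B\cdot\nabla,\qquad A=\nabla u,\qquad M=\nabla B,
$$
where $A$ and $M$ are Jacobian matrices. For a smooth compactly supported matrix field $\tilde M$, put
$$
G_1=D\tilde M+\tilde MA-A\tilde M,\qquad
G_2=\partial_B\tilde M+\tilde MM+(M-\tilde M)\tilde M,
$$
and $G=\|G_1\|_\infty+\|G_2\|_\infty$.

**Lemma 5.1.** *Suppose that, for some $\Lambda\ge1$,*
$$
\|M-\tilde M\|_\infty\le1,\qquad\|\nabla z\|_\infty+G\le e^\Lambda,\qquad
\int_0^T\big(\|A\|_\infty+(T-t)G\big)\,dt\le\Lambda. \tag{5.1}
$$

1. *If a divergence-free pair $e\in C([0,T];H^\infty)$ solves the linearization of (1.1) about $z$ with forcing $\mathcal R$, then*
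$$
\sup_t\|e\|_2\le e^{C\Lambda}\big(\|e(0)\|_2+\sup_t\|\mathcal R\|_2\big).
$$
2. *Suppose $\lambda\ge1$, $\|\nabla^2z\|_\infty\le\lambda$, and $\|\nabla^iz(0)\|_2\le\lambda^i$ for $0\le i\le k$. Then $\sup_t\|\nabla^kz\|_2\le e^{C_k\Lambda}\lambda^k$.*

*Proof.* **A linear estimate.** Let $v,b$ be finite families of vector fields. Let $\mathcal D=\partial_B+\mathcal M$, where the bounded matrix $\mathcal M$ acts only on the index of the family and satisfies $D\mathcal M=0$. Suppose
$$
Dv+Av+\pi=\mathcal Db+Mb+f_1,\qquad Db+Mv=\mathcal Dv+Ab+f_2, \tag{5.2}
$$
where $|\int\pi\cdot v|\le\Pi(t)\|v\|_2$. We claim that
$$
\sup_t\|(v,b)\|_2\le e^{C\Lambda}\Big(\|(v,b)(0)\|_2+\sup_t\big(\Pi+\|f_1\|_2+\|f_2\|_2\big)\Big), \tag{5.3}
$$
with $C$ depending only on a bound for $\mathcal M$.

The induction equation gives
$$
[D,\mathcal D]=0,\qquad DM=\partial_BA+AM-MA. \tag{5.4}
$$
Define $\xi$ by $D\xi=v+A\xi$ and $\xi(0)=0$. Put
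$$
\eta=b+M\xi-\mathcal D\xi,\qquad\beta=b+\tilde M\xi .
$$
Direct calculation, using (5.4) and substituting $\mathcal D\xi=b+M\xi-\eta$, gives
$$
\begin{aligned}
D\eta&=A\eta+f_2,\\
D\beta&=\mathcal Dv+A\beta-(M-\tilde M)v+G_1\xi+f_2,\\
Dv&=\mathcal D\beta-Av+(M-\tilde M)\beta-G_2\xi+\tilde M\eta-\pi+f_1 .
\end{aligned}
$$
The first equation gives $\|\eta\|_2\le e^\Lambda(\|b(0)\|_2+\sup_t\|f_2\|_2)$. Set
$$
\kappa(t)=1+\int_0^tG,\qquad\mathcal E^2=\|v\|_2^2+\|\beta\|_2^2+\kappa^2\|\xi\|_2^2 .
$$
Since $u\cdot\nabla$ and $\partial_B$ are skew-adjoint on $L^2$,
$$
\dot{\mathcal E}\le C\Big(\|A\|_\infty+\kappa+\frac{\dot\kappa}\kappa\Big)\mathcal E+\|\tilde M\|_\infty\|\eta\|_2+\Pi+\|f_1\|_2+\|f_2\|_2 .
$$
By (5.1), the coefficient of $\mathcal E$ has integral at most $C\Lambda$. Also $\|\tilde M\|_\infty\le2e^\Lambda$ and $b=\beta-\tilde M\xi$. This proves (5.3). Part 1 is the case in which $\mathcal M=0$, $\pi$ is a gradient and $\Pi=0$.

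**Higher derivatives.** The case $k=0$ of part 2 is conservation of energy. The case $k=1$ is part 1 applied to $\partial_{x_i}z$.

Let $k\ge2$. Let $X$ be the flow of $u$, and let $Y_1,Y_2$ be the columns of $Y=(\nabla X)\circ X^{-1}$. Then
$$
|Y|+|Y^{-1}|\le e^{C\Lambda},\qquad|\nabla Y|\le e^{C\Lambda}\lambda .
$$
The fields $B$ and $Y_a$ are the push-forwards under $X$ of $B(0)$ and $\partial_{x_a}$. Push-forwards preserve Lie brackets, so
$$
DY_a=AY_a,\qquad\partial_BY_a=MY_a-\sum_cm_a^cY_c,\qquad m_a^c=(\partial_{x_a}B_c(0))\circ X^{-1}. \tag{5.5}
$$
For a function $f$, let $f^{[k]}$ be the family $\nabla^kf(Y_{a_1},\dots,Y_{a_k})$. Let $\mathcal M$ be the sum of the actions of $(m_a^c)$ on its $k$ indices. Then $D\mathcal M=0$ and $|\mathcal M|\le C_k$. Leibniz's rule and (5.5) give
$$
(Df)^{[k]}=Df^{[k]}+u^{[k]}\cdot\nabla f+\cdots,\qquad
(\partial_Bf)^{[k]}=\mathcal Df^{[k]}+B^{[k]}\cdot\nabla f+\cdots .
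$$
The omitted terms are contractions of $\nabla^iz\otimes\nabla^{k+1-i}f$, for $2\le i\le k-1$, with $k$ copies of $Y$.

Thus $(v,b)=(u^{[k]},B^{[k]})$ solves (5.2) with $\pi=(\nabla p)^{[k]}$. By the Gagliardo–Nirenberg product inequality,
$$
\|f_1\|_2+\|f_2\|_2\le e^{C_k\Lambda}\|\nabla^2z\|_\infty\|\nabla^{k-1}z\|_2 .
$$
For the pressure, write $(g^{IJ})=(YY^{\mathsf T})^{\otimes k}$, and let $\nabla_I$ denote the $k$th-order derivative with indices $I$. Since $\operatorname{div}u=0$,
$$
\int\pi\cdot v=\sum_{I,J}\int g^{IJ}\,\nabla\nabla_Ip\cdot\nabla_Ju=-\sum_{I,J}\int\nabla_Ip\;\nabla g^{IJ}\cdot\nabla_Ju .
$$
The equation $-\Delta p=\operatorname{tr}(A^2-M^2)$ gives $\|\nabla^kp\|_2\le C_k\|\nabla z\|_\infty\|\nabla^{k-1}z\|_2$. We may therefore take $\Pi=e^{C_k\Lambda}\lambda\|\nabla^{k-1}z\|_2$. Now (5.3) yields
$$
\sup_t\|\nabla^kz\|_2\le e^{C_k\Lambda}\Big(\lambda^k+\lambda\sup_t\|\nabla^{k-1}z\|_2\Big),
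$$
and part 2 follows by induction. ∎

## 6. Proof of the theorem

System (1.1) is invariant under $z\mapsto\ell z(t,x/\ell)$. This scaling preserves $\|\nabla z\|_\infty$, $\|\nabla^2z\|_2$, and the quantity $g$ in (d). The system is also invariant under exchanging the two coordinates, which reverses the sign of the stretch. So Proposition 4.1 can be used whenever $s$ or $-s$ is admissible.

We choose $N$ large, and then $L_0$ large in terms of $N$. In Section 6.1, the constants $C$ are independent of $N$, $L_0$ and $n$.

### 6.1. Exact solutions with finitely many layers

We construct symmetric $H^\infty$ solutions
$$
z_n=\sum_{m=0}^n(Z_m+e_m)\quad\text{on }[0,T_{n+1}]
$$
with the following three properties.

- The stretch $s_n$ of $z_n$ is, up to sign, admissible with parameters $(L_{n+1};t_n,t_{n+1},T_{n+1})$, and $L_{n+1}\ge1.09L_n$.
- For $m\ge1$, the pair $Z_m=(v_m,b_m)$ is the layer associated with $s_{m-1}$, rescaled by $\ell_m=e^{-NL_m}$.
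- The corrections satisfy $e_m(0)=0$ and
$$
\|\nabla^ie_m\|_\infty\le\ell_m^{\,1.05-i},\qquad i=0,1,2. \tag{6.1}
$$

Let $z_0=Z_0$ be the initial layer with parameter $L_0$, rescaled by $\ell_0=e^{-NL_0}$. Put $e_0=0$, $t_0=0$ and $T_0=1$.

Suppose $z_{n-1}$ has been constructed. The growth of $L_m$ implies
$$
\ell_m/\ell_{m-1}\le\ell_m^{0.08},\qquad\sum_{m\le n}L_m\le CL_n. \tag{6.2}
$$
Let $Z_n$ be the next layer, defined on $[0,\bar t_n]$. Let $z_n$ be the exact solution with data $z_{n-1}(0)+Z_n(0)$, and put $e_n=z_n-z_{n-1}-Z_n$. Consider any interval $[0,T']\subset[0,\bar t_n]$ on which $z_n$ exists and (6.1) holds for $m=n$. We improve that bound.

**The hypotheses of Lemma 5.1.** Take $\tilde M=\sum_{m\le n}\nabla b_m$. For large $N$, the annuli supporting different layers are disjoint. Properties (a), (c), (d) and (6.1) give $\|\nabla B_n(0)\|_\infty\le1$, $\|M-\tilde M\|_\infty\le1$, and, for $m\le n$,
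$$
\|\nabla z_m\|_\infty\le e^{CL_m},\qquad\|\nabla^2z_m\|_\infty\le\frac{e^{CL_m}}{\ell_m},\qquad\int_0^{T'}\|A\|_\infty\le CL_n. \tag{6.3}
$$

Fix $1\le m\le n$, and put $U_m=\nabla u_{m-1}(t,0)\,x$. The magnetic field of $z_{m-1}$ vanishes near the origin, because it does so initially and the flow fixes the origin. Hence $z_{m-1}-(U_m,0)$ and its gradient vanish at the origin. Write
$$
z'=z_n-(U_m,0)-Z_m=\big(z_{m-1}-(U_m,0)\big)+e_m+\sum_{m<l\le n}(Z_l+e_l).
$$
On $\operatorname{supp}b_m$ we have
$$
\ell_m^{-1}|z'|+|\nabla z'|\le e^{CL_m}\ell_m^{0.05}. \tag{6.4}
$$
Indeed, the first summand contributes at most $e^{CL_m}\ell_m/\ell_{m-1}$, by Taylor's formula and (6.3). The corrections obey (6.1). By the decay in (c), each $Z_l$ with $l>m$ contributes at most $e^{CL_l}\ell_l/\ell_m\le\ell_l^{0.05}$.

If $z'$ were zero, the exact induction equation in (b) would give
$$
G_1=b_m\cdot\nabla\nabla v_m,\qquad G_2=\nabla(b_m\cdot\nabla b_m)\qquad\text{on }\operatorname{supp}b_m .
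$$
For fixed $\tilde M$, the expressions $G_1$ and $G_2$ involve only $z_n$ and $\nabla z_n$. By (6.4) and (c), their actual values differ from these by at most $e^{CL_m}\ell_m^{0.05}\le1$.

Consequently $G\le2+\sum_{m\le n}g_m$, where $g_m$ is the function in (d) for the $m$th layer. Thus $G\le e^{CL_n}$ and
$$
\int_0^{T'}(T'-t)G\,dt\le C(n+1)\le CL_n .
$$
So Lemma 5.1 applies to $z_n$ with $\Lambda=CL_n$.

**The error estimate.** Apply Lemma 5.1(2) with $\lambda=e^{CL_n}/\ell_n$. Apply it in the same way to $z_{n-1}$, and use (c) for $Z_n$. This gives
$$
\|\nabla^{1000}e_n\|_2\le e^{CL_n}\ell_n^{-1000}. \tag{6.5}
$$

The pair $z_{n-1}+Z_n$ solves (1.1) up to two residuals. The first is the rescaled force from (b), whose $L^2$ norm is at most $\ell_n^3$. The second consists of the cross terms between $Z_n$ and $z_{n-1}-(U_n,0)$. These are bounded pointwise by
$$
C\|\nabla^2z_{n-1}\|_\infty\big(|x||Z_n|+|x|^2|\nabla Z_n|\big).
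$$
By (c), (6.2) and (6.3), the total residual has $L^2$ norm at most $e^{CL_n}\ell_n^3/\ell_{n-1}\le e^{CL_n}\ell_n^{2.08}$.

The correction $e_n$ solves the linearization about $z_n$, forced by this residual and by quadratic terms bounded by $C|e_n||\nabla e_n|$. Lemma 5.1(1) gives
$$
\sup_t\|e_n\|_2\le e^{CL_n}\Big(\ell_n^{2.08}+\ell_n^{0.05}\sup_t\|e_n\|_2\Big).
$$
For large $N$ the last term is absorbed. Interpolating with (6.5), for $i=0,1,2$,
$$
\|\nabla^ie_n\|_\infty\le C\|e_n\|_2^{1-\frac{i+1}{1000}}\|\nabla^{1000}e_n\|_2^{\frac{i+1}{1000}}
\le e^{CL_n}\ell_n^{1.07-i}\le\tfrac12\ell_n^{1.05-i},
$$
again for large $N$.

This closes the bootstrap. By (1.2), $z_n$ exists on $[0,\bar t_n]$ and satisfies (6.1) there. Since $\|\nabla e_n\|_\infty\le1$, property (g) applies to its stretch and completes the induction.

### 6.2. The initial data

Let $u_0$ be the initial velocity of the layer $Z_0$, and let $B_0=\sum_{n\ge1}b_n(0)$. Then $u_0\in H^\infty$ and $\operatorname{curl}u_0\in C_c^\infty$. The supports of the seeds shrink to the origin, so $B_0$ is compactly supported and smooth elsewhere. For large $N$, (a) and (c) give
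$$
\|b_n(0)\|_2\le\ell_n,\qquad\|\nabla^2b_n(0)\|_2\le e^{-0.03L_n},\qquad\|\nabla^3b_n(0)\|_2\le e^{2NL_n}.
$$
With $\alpha=1/(100N)$, interpolation gives $\|b_n(0)\|_{H^{2+\alpha}}\le Ce^{-L_n/200}$. Hence the series converges in $H^{2+\alpha}$.

### 6.3. The limiting solution

Put $\tau_n=T_n-t_n$. By (g) and Lemma 3.1, the intervals $[t_n,T_n]$ are nested, and
$$
\vartheta\tau_n\le\tau_{n+1}\le\tfrac12\tau_n,\qquad t_{n+1}-t_n\ge c\tau_n. \tag{6.6}
$$
They shrink to a time $T\in(0,1]$.

Fix $n$ and work on $[0,t_{n+2}]$. Property (e) applies there to every layer with $m\ge n+3$. Its velocity bound and (6.1) show that the stretches $s_m$ are bounded on this interval uniformly in $m$. Its magnetic bound then shows that $\sum_m\|\nabla b_m\|_\infty$ converges uniformly. Therefore
$$
z=\sum_{m\ge0}(Z_m+e_m)
$$
converges in $W^{1,\infty}$, uniformly on $[0,t_{n+2}]$.

By (1.2), the partial sums are uniformly bounded in $H^{2+\alpha}$ on this interval. So $z$ solves (1.1) with data $(u_0,B_0)$. By the $L^2$ uniqueness estimate and the continuation criterion, it is the $H^{2+\alpha}$ solution on $[0,T)$.

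### 6.4. Blowup

Let $t\in[t_{n+1},t_{n+2}]$ with $n$ large. By (6.6), $T-t\asymp\tau_n$. The curls of different layers have disjoint supports, and $\sum_m\|\nabla e_m\|_\infty\le1$. Use (f) for $m\le n+2$ and (e) for $m\ge n+3$. Since $t\in[\underline t_n,\bar t_n]$, the lower bounds in (f) apply to layer $n$. We obtain
$$
\frac c{\tau_n}-2\le\|\operatorname{curl}u(t)\|_\infty\le\frac C{\tau_n},\qquad
\|\operatorname{curl}B(t)\|_\infty\ge e^{0.4L_n}-2 .
$$
Finally, $L_n\ge1.09^n$ and $T-t\ge c\vartheta^n$, so $L_n\ge c(T-t)^{-c}$ for some $c>0$. These are the bounds in the theorem. In particular, the solution cannot be continued to time $T$ in $H^{2+\alpha}$. ∎
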